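\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{Op}{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}

\title{Global control of a collisionless plasma by a voltage applied on a small part of the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a plasma made of several species of particles, governed by the three-dimensional Vlasov--Poisson system in a bounded chamber. The only control is the electric potential on an arbitrarily small open part of the wall. Thus no particle is injected or removed, and the applied potential is harmonic. Which states can be reached, without any particle touching the wall? We prove that, in any positive time and for data of any size, the characteristics can be made to approximate in $C^k$ a Hamiltonian diffeomorphism prescribed independently for each species. In particular, the distribution functions of the densities are the only obstruction to approximate controllability in $L^p$. The plasma is required to lie in a region diffeomorphic to a ball, which may be the whole chamber. The proof adapts the impulsive strategy of Glass, Kolumb\'an and Sueur, in which harmonic pulses act through the square of their gradient.
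\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{The model without control}

The basic kinetic model for a plasma enclosed in a metallic chamber is the Vlasov--Poisson system. The chamber is a bounded, connected, open set $\Omega\subset\R^3$ with smooth boundary. It contains $n\ge1$ species of particles. The species $a$ has a density $f_a(t,x,v)\ge0$, a charge $q_a$ and a charge-to-mass ratio $c_a$. The densities and the electric potential $\phi$ satisfy
\begin{equation}\label{VP}
\partial_tf_a+v\cdot\nabla_xf_a-c_a\nabla\phi\cdot\nabla_vf_a=0,\qquad
-\Delta\phi=\sum_{b=1}^nq_b\int_{\R^3}f_b\,dv,\qquad f_a|_{t=0}=f_{a,0}.
\end{equation}
In the absence of control the wall is grounded: $\phi=0$ on $\partial\Omega$. We assume that the $c_a$ are nonzero and pairwise distinct, which is necessary if the species are to be steered independently. The $q_a$ are arbitrary real numbers, so attractive interactions are covered as well.

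We only deal with \emph{confined} solutions, that is, smooth solutions whose densities have compact support in $[0,T]\times\Omega\times\R^3$. No boundary condition is then needed for $f_a$. We use the classical local theory in the following form. For data in $C_0^\infty(\Omega\times\R^3)$ and smooth boundary values of $\phi$, there is a unique confined solution for short times, and it can be continued as long as its support remains in a compact subset of $\Omega\times\R^3$. See \cite{Rein} for the whole space. The argument is the same here, because the Green function of $\Omega$ differs from $\Gamma(x-y)=1/(4\pi|x-y|)$ by a smooth function on $\Omega\times\Omega$.

The density $f_a$ is transported by the characteristic flow $Z_{a,t}$ of the Hamiltonian $\frac12|v|^2+c_a\phi(t,x)$. For an open set $U\subset\R^6$, let $\Ham_c(U)$ be the group of time-one maps of smooth time-dependent Hamiltonians with compact support in $U$. If the characteristics issued from a compact set $K$ stay in $U$, then cutting off the Hamiltonian shows that
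\begin{equation}\label{cut}
Z_{a,t}\text{ coincides near $K$ with an element of }\Ham_c(U).
\end{equation}
In particular $f_a(t)$ and $f_{a,0}$ are \emph{equimeasurable}: the sets $\{f_a(t)>\mu\}$ and $\{f_{a,0}>\mu\}$ have the same measure for every $\mu>0$.

\subsection{The control problem and the main result}

Let $\Sigma$ be a nonempty open subset of $\partial\Omega$. We suppose that the voltage can be chosen on $\Sigma$, while the rest of the wall remains grounded:
\begin{equation}\label{BC}
\phi=g\ \text{ on }[0,T]\times\partial\Omega,\qquad g\in C_0^\infty((0,T)\times\Sigma).
\end{equation}
Property \eqref{cut} holds whatever $g$ is. The question is whether anything else restricts the states that can be approached. There are reasons to think so. The applied potential is harmonic, hence it never has a well (Earnshaw's theorem). It cannot be localized in the chamber, it does not depend on the velocity, and it is common to all the species.

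We fix an open set $\cO\subset\Omega$ diffeomorphic to the open unit ball, and we set $U=\cO\times\R^3$. If the chamber is itself diffeomorphic to a ball, for instance convex, one takes $\cO=\Omega$. If it is a solid torus, one may remove a single cross-section. For a map defined near a compact set $K$, the norm $\|\cdot\|_{C^k(K)}$ is the supremum on $K$ of its derivatives of order at most $k$.

Our main result says that, for plasmas in $\cO$, there is no other restriction.

\begin{theorem}\label{main}
Let $T>0$, let $K\subset U$ be compact, and let $f_{1,0},\dots,f_{n,0}$ be smooth nonnegative functions supported in $K$. Let $\Phi_1,\dots,\Phi_n\in\Ham_c(U)$, $k\ge1$ and $\eps>0$. Then there is a control $g\in C_0^\infty((0,T)\times\Sigma)$ such that \eqref{VP}, \eqref{BC} has a confined solution on $[0,T]$, the characteristics issued from $K$ remain in $U$, and
\[
\|Z_{a,T}-\Phi_a\|_{C^k(K)}<\eps\qquad\text{for }a=1,\dots,n.
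\]
\end{theorem}

\begin{remark}\label{forever}
The control can be continued to $[0,+\infty)$ in such a way that the solution is global and all the particles stay forever in a fixed compact subset of $\Omega$. See Section \ref{S-hold}.
\end{remark}

In terms of the densities we obtain the following characterization.

\begin{theorem}\label{Lp}
Let $T>0$, $1\le p<\infty$, and let $f_{a,0},f_{a,1}\in C_0^\infty(U)$ be nonnegative. Then $(f_{a,1})_a$ is a limit in $L^p$ of states reached at time $T$ from $(f_{a,0})_a$ by confined solutions of \eqref{VP}, \eqref{BC} if and only if $f_{a,0}$ and $f_{a,1}$ are equimeasurable for every $a$. In that case the approximating states can be chosen with supports in a fixed bounded set, so that their kinetic energies converge too.
\end{theorem}

\noindent{\bf References.} The controllability of the Vlasov--Poisson system was first established by Glass \cite{G}. It was extended by Glass and Han-Kwan to given external force fields \cite{GH1} and to the Vlasov--Maxwell system \cite{GH2}. These results are exact, but the control is a source term which creates and removes particles. Control by external fields has been studied through optimal control \cite{Kn,KW} and through the suppression of instabilities \cite{ELMY}. To our knowledge, the controllability of the system by the wall voltage had remained open, even locally and for one species. In plasma physics, the role of rearrangements goes back to Gardner \cite{Ga}, and the limits of phase-space manipulation by fields are discussed in \cite{Q}.

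The closest mathematical result known to us is due to Kazandjian, Pozzoli and Sigalotti \cite{KPS}. They prove small-time approximate controllability for linear Liouville equations on $\R^d$ and $\mathbb T^d$, with finitely many control potentials, some of which are not harmonic. That work has no wall, no self-consistent field and only one species. It is related to results on bilinear Schr\"odinger equations \cite{DN,BP}. For a Schr\"odinger equation controlled by a gate voltage, generic controllability was obtained in \cite{MPS}.

Our starting point is the paper \cite{GKS} by Glass, Kolumb\'an and Sueur on a rigid body in a perfect fluid. There a short and strong harmonic potential $\alpha$, produced from a piece of the boundary by Runge's theorem, acts through $|\nabla\alpha|^2$ while its linear effect is cancelled. For a charged particle this quadratic term is the ponderomotive potential of Paul traps \cite{Pa}. The other ideas that we borrow are credited where they are used.

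\subsection{Generalizations and open problems}

Our controllability is only approximate, and the proof gives no useful bound on the voltage. It also uses particle speeds which are unbounded as $\eps\to0$, so it does not apply to relativistic models. Two further questions are left open.

\begin{Op}
Does Theorem \ref{main} hold with $U=\Omega\times\R^3$ in a solid torus, when the plasma forms a closed ring?
\end{Op}

\begin{Op}
Can $g$ be taken in the span of finitely many functions of $C_0^\infty(\Sigma)$, chosen independently of the data and of $\eps$?
\end{Op}

\subsection{Plan of the paper and main ideas behind the proof of Theorem \ref{main}}

In Section \ref{S-ref} we rewrite the system in the frame of the test particles, which feel only the applied field. If the cloud has size $s(t)$, the effect of its own field is measured by $\int dt/s(t)$.

In Section \ref{S-red} we reduce Theorems \ref{main} and \ref{Lp} to a short-time statement, Theorem \ref{short}.

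Section \ref{S-short} contains the proof of Theorem \ref{short}. The plasma is gathered into a small ball, and then focused by a lens to a size $\lambda\ll1$. At this scale any fixed manoeuvre takes a time of order $\lambda^2$, stays far from the wall, and changes the above integral by only $O(\lambda)$. The cloud is then defocused and spread out again.

Section \ref{S-quad} shows that harmonic pulses can act on each species separately, and that their quadratic effect produces the lens. In \cite{GKS} the attainable forces form a convex cone which is the whole space. Here the corresponding cone contains only subharmonic potentials, see Remark \ref{sub}.

In Section \ref{S-whole} we recover the missing sign by sending the particles through a focus: a lens followed by a suitable free flight is a map of order six. This gives the controllability of test particles in the whole space.

Section \ref{S-design} adapts the control to the shape of the chamber and localizes it on $\Sigma$.

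\section{Reformulation in the frame of the test particles}\label{S-ref}

Let $\chi:B(0,1)\to\cO$ be a diffeomorphism. After a translation, $\chi(0)=0$. For $0<r<1$ we set $\cO_r=\chi(B(0,r))$ and $U_r=\cO_r\times\R^3$.

For $\bar g\in C_0^\infty(\Sigma)$, let $\mathcal A[\bar g]$ be the harmonic function in $\Omega$ with boundary value $\bar g$. Then $\phi=\mathcal A[g(t)]+\phi^{\rm s}$, where the self-consistent part $\phi^{\rm s}$ vanishes on the wall. The \emph{test flow} $\Psi_{a,t}=(X_{a,t},V_{a,t})$ is the flow of
\[
\dot X=V,\qquad \dot V=-c_a\nabla\mathcal A[g(t)](X).
\]
It does not depend on the plasma.

Fix $k\ge1$, $r<1$ and compact sets $K,K'\subset U_r$ with $K\subset\operatorname{int}K'$. For an $\R^3$-valued map $X$ defined near $K'$, we set
\[
[X]=\|X\|_{C^{k+2}(K')}+\sup_{K'}\big|(DX\,DX^{T})^{-1}\big|.
\]
This is finite exactly when $X$ is a submersion on $K'$, and it is continuous in $C^{k+2}(K')$ at every submersion.

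\begin{proposition}\label{pert}
There is a continuous nondecreasing function $\Theta$, and for each $M>0$ there are $\delta,C>0$, all independent of $g$ and $T$, with the following property. Assume that $X_{a,t}(K')\subset\cO_r$ for all $a$ and $t\in[0,T]$, and that for some measurable $s:[0,T]\to(0,2]$,
\begin{equation}\label{I}
I:=\int_0^T\Theta\Big(\max_a\,[X_{a,t}/s(t)]\Big)\frac{dt}{s(t)}\le\delta .
\end{equation}
Then for all smooth data supported in $K$ with $\|f_{a,0}\|_{C^k}\le M$, there is a confined solution on $[0,T]$, and near $K$ one has $Z_{a,t}=\Psi_{a,t}\circ Y_{a,t}$ with
\[
Y_{a,t}(K)\subset K',\qquad\|Y_{a,t}-\Id\|_{C^k(K)}\le CI .
\]
\end{proposition}

Note that the velocities $V_{a,t}$, which will be very large, do not appear in \eqref{I}.

\begin{proof}
Choose a compact set $K''$ with $K\subset\operatorname{int}K''$ and $K''\subset\operatorname{int}K'$.

\emph{Estimate of the field.} Let $0<s\le2$, and let $X_b=s\hat X_b$ map $K'$ into $\cO_r$, with $[\hat X_b]\le A$ for all $b$. Let $h_b\in C^k$ be supported in $K''$. Denote by $\psi$ the potential, vanishing on the wall, of the charge $\sum_bq_b(X_b)_\#h_b$, where $\#$ is the push-forward of densities. We claim that
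\begin{equation}\label{field}
\|\psi\circ X_a\|_{C^{k+1}(K')}\le\Theta(A)\,s^{-1}\max_b\|h_b\|_{C^k}.
\end{equation}
Indeed, $K''$ is covered by a number $C(A)$ of balls in each of which $\hat X_b$ can be completed into a coordinate system, with bounds $C(A)$ in $C^{k+1}$ for the chart and its inverse. Using a partition of unity and integrating in the three other coordinates, we see that $\hat\rho=\sum_bq_b(\hat X_b)_\#h_b$ is supported in $B(0,A)$ and satisfies $\|\hat\rho\|_{C^k}\le C(A)\max_b\|h_b\|_{C^k}$. By scaling,
\[
\psi\circ X_a=s^{-1}(\Gamma*\hat\rho)\circ\hat X_a+\psi^{\rm reg}\circ X_a,
\]
where $\psi^{\rm reg}$ comes from the smooth part of the Green function. Since $\Gamma$ and $\nabla\Gamma$ are locally integrable, $\|\Gamma*\hat\rho\|_{C^{k+1}}\le C(A)\|\hat\rho\|_{C^k}$. Moreover $\|\psi^{\rm reg}\|_{C^{k+1}(\overline{\cO_r})}\le C\sum_b\|h_b\|_{L^1}$ and $\|X_a\|_{C^{k+1}(K')}\le2A$. This proves \eqref{field}, and we may take $\Theta$ continuous and nondecreasing.

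\emph{Estimate of the flow.} Set $Y_{a,t}=\Psi_{a,t}^{-1}\circ Z_{a,t}$, and let $h_a(t)$ be the function $f_{a,0}$ transported by $Y_{a,t}$. We work on a time interval on which the solution exists, $Y_{a,t}(K)\subset K''$ and $\|h_a(t)\|_{C^k}\le2M$ for all $a$.

Since $\Psi_{a,t}$ is symplectic, $\int f_a\,dv=(X_{a,t})_\#h_a(t)$, and $Y_{a,t}$ is the flow of the Hamiltonian $c_a\phi^{\rm s}(t)\circ X_{a,t}$. By \eqref{field}, the corresponding vector field has norm at most $CMI$ in $L^1_tC^k(K')$. For $I\le1$, Gronwall's lemma gives
\[
\|Y_{a,t}-\Id\|_{C^k(K)}\le CI,\qquad\|h_a(t)\|_{C^k}\le M(1+CI),
\]
where $C$ depends on $M$. If $\delta$ is small, these bounds are strictly better than the ones assumed. A continuity argument and the continuation criterion complete the proof.
\end{proof}

\section{Reduction to a short-time result}\label{S-red}

In this section we deduce Theorems \ref{main} and \ref{Lp} from the following statement. In it, one and the same voltage works for a whole class of plasmas.

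\begin{theorem}\label{short}
Let $r<1$, let $K\subset U_r$ be compact, and let $\Phi_1,\dots,\Phi_n\in\Ham_c(U_r)$, $k\ge1$ and $M,\eps>0$. There are $\tau\in(0,\eps)$ and $g\in C_0^\infty((0,\tau)\times\Sigma)$ such that, for all smooth data supported in $K$ with $\|f_{a,0}\|_{C^k}\le M$, there is a confined solution on $[0,\tau]$, the characteristics issued from $K$ remain in $U_r$, and $\|Z_{a,\tau}-\Phi_a\|_{C^k(K)}<\eps$ for all $a$.
\end{theorem}

\subsection{Proof of Theorem \ref{main} from Theorem \ref{short}}\label{S-hold}

Choose $r$ such that $K\subset U_r$ and $\Phi_a\in\Ham_c(U_r)$ for all $a$. We may reduce $\eps$ so that the closed $\eps$-neighbourhood $K_1$ of $\bigcup_a\Phi_a(K)$ lies in $U_r$. Call a time $t$ \emph{good} if $\|Z_{a,t}-\Phi_a\|_{C^k(K)}\le\eps/2$ for all $a$. Theorem \ref{short} provides a good time smaller than $T$.

At a good time the densities are supported in $K_1$. They are bounded in $C^k$ by a fixed constant, because $Z_{a,t}$ is symplectic and bounded in $C^k(K)$. We apply Proposition \ref{pert} on $K_1$ with $g=0$ and $s=1$. It gives $h>0$, the same for all good times $t$, such that the uncontrolled solution exists on $[t,t+h]$ and satisfies $\|Z_{a,t'}-\Phi_a\|_{C^k(K)}<\eps$ on that interval.

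By \eqref{cut}, $Z_{a,t+h}$ coincides near $K$ with some $\tilde Z_a\in\Ham_c(U_r)$. We apply Theorem \ref{short} on $K_1$ to the maps $\Phi_a\circ\tilde Z_a^{-1}$, with a sufficiently high accuracy. This leads to a new good time, as soon after $t+h$ as we wish. If $t+h<T$, we make sure that it comes before $T$.

We repeat this cycle indefinitely. Each cycle lasts at least $h$, so we obtain a smooth control on $[0,+\infty)$, and the particles never leave $\cO_r$. The time $T$ belongs to one of the intervals $[t,t+h]$. This proves Theorem \ref{main} and Remark \ref{forever}. \qed

\subsection{Proof of Theorem \ref{Lp} from Theorem \ref{main}}

We recall that the decreasing rearrangement is a contraction in $L^p$. Together with \eqref{cut}, this shows that the condition is necessary. For the converse we use the following lemma, which is essentially due to Katok \cite{Ka}, see also \cite{KPS}.

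\begin{lemma}\label{katok}
Let $U'\subset\R^6$ be open and connected, and let $f_0,f_1\in C_0^\infty(U')$ be nonnegative and equimeasurable. Then $\inf\{\|f_0\circ\Phi^{-1}-f_1\|_{L^p}:\Phi\in\Ham_c(U')\}=0$.
\end{lemma}

\begin{proof}
Take a fine cubic grid. Cover the two supports by finitely many of its cubes, contained in $U'$ and connected through their faces. Let $\bar f_i$ be obtained by averaging $f_i$ on each cube. Let $\varpi$ be a permutation of the cubes which matches the values of $\bar f_0$ and $\bar f_1$ in increasing order. By the contraction property,
\[
\|\bar f_0\circ\varpi^{-1}-\bar f_1\|_{L^p}\le\|\bar f_0-f_0\|_{L^p}+\|\bar f_1-f_1\|_{L^p},
\]
and this is as small as we wish. Now $\varpi$ is a product of transpositions of adjacent cubes. It therefore suffices to exchange two adjacent cubes, up to a set of arbitrarily small measure, by a Hamiltonian flow supported in their union.

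This union is $\mathcal R\times\mathcal C$, where $\mathcal R$ is a rectangle in one of the planes $(x_j,v_j)$, which we centre at $0$, and $\mathcal C$ is a four-dimensional cube. Let $\gamma$ be the gauge of a smooth, convex, centrally symmetric domain which almost fills $\mathcal R$. By homogeneity, all the orbits of the Hamiltonian $\gamma^2$ in the punctured plane have the same period. By symmetry, the flow at half this period is $-\Id$. We use the Hamiltonian $\psi_1(\gamma^2)\psi_2$, where $\psi_1\in C_0^\infty(0,1)$ is the identity on most of $(0,1)$ and $\psi_2\in C_0^\infty(\operatorname{int}\mathcal C)$ equals $1$ on most of $\mathcal C$.
\end{proof}

Apply the lemma to each species, in a set $U'=\cO_r\times B(0,R)$ containing all the supports. Then apply Theorem \ref{main} to the resulting maps $\Phi_a$. The maps $Z_{a,T}$ and $\Phi_a$ preserve the measure and are uniformly close on the support of $f_{a,0}$. Hence $f_a(T)$ is close to $f_{a,0}\circ\Phi_a^{-1}$ in $L^p$, and its support lies within distance $\eps$ of $U'$. \qed

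\section{Proof of the short-time result Theorem \ref{short}}\label{S-short}

\subsection{Kicks and drifts}

We first work with instantaneous pulses, for test particles in the whole space. Unless a norm is specified, maps converge in $C^\infty_{\rm loc}$. We write $\pi(x,v)=x$ and $c=(c_1,\dots,c_n)$. Operations on $n$-tuples are performed componentwise, and a single function or map is identified with the tuple having equal entries.

For a tuple $F=(F_1,\dots,F_n)$ of smooth functions on $\R^3$ and for $\tau\in\R$, the \emph{kick} $\sK_F$ and the \emph{drift} $\sD_\tau$ act on the species $a$ by
\[
\sK_F(x,v)=(x,v-\nabla F_a(x)),\qquad\sD_\tau(x,v)=(x+\tau v,v).
\]
A \emph{sequence} is a finite succession of kicks and of drifts with $\tau\ge0$. A kick takes no time, and $\sD_\tau$ is a free flight of duration $\tau$. We denote a sequence and its composed map by the same letter. Its \emph{positions} are the maps $X_{a,t}$ which send the initial point to the position at time $t$. They are submersions, being components of diffeomorphisms. A sequence is \emph{harmonic} if all its kicks are of the form $\sK_{c\alpha}$ with $\alpha$ a harmonic polynomial.

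\begin{definition}\label{defimp}
A tuple $F$ is an \emph{impulse} if there are harmonic sequences which converge to $\sK_F$, whose durations tend to $0$, and whose positions converge to $\pi$ uniformly in time.
\end{definition}

Since composition is continuous in $C^\infty_{\rm loc}$, induction on the number of kicks gives the following lemma.

\begin{lemma}\label{subst}
Let $Q$ be a sequence whose kicks are given by impulses. Replace each kick by the harmonic sequences of Definition \ref{defimp}. The resulting harmonic sequences converge to $Q$, and the inserted time tends to $0$. Their positions converge uniformly in time to those of $Q$, if the clock of $Q$ is stopped during the insertions.
\end{lemma}

We now state the four ingredients of the proof. Let $\Ham$ be the group of endpoints of smooth paths of diffeomorphisms of $\R^6$ which start at $\Id$ and are generated by a Hamiltonian. It contains $\Ham_c(U)$, the kicks, the drifts and the linear symplectic maps.

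\begin{proposition}\label{P-imp}
Every tuple of harmonic polynomials is an impulse. So is every function
\begin{equation}\label{W}
W=\mu|x|^2+\alpha,\qquad\mu\ge0,\quad\alpha\text{ a harmonic polynomial}.
\end{equation}
\end{proposition}

\begin{proposition}\label{P-whole}
Every tuple of elements of $\Ham$ is a limit of harmonic sequences.
\end{proposition}

No bound on the durations or on the positions is claimed in Proposition \ref{P-whole}.

\begin{proposition}\label{P-gather}
Let $0<r_1<r_0<1$. There are functions $W_1,\dots,W_N$ of the form \eqref{W} such that the maps
\[
\xi_{0,1}=\Id,\qquad\xi_{j,\theta}=(\Id-\theta\nabla W_j)\circ\xi_{j-1,1}\quad(1\le j\le N,\ 0\le\theta\le1)
\]
send $\overline{\cO_{r_0}}$ into itself, have invertible differentials on this set, and satisfy $\xi_{N,1}(\overline{\cO_{r_0}})\subset\cO_{r_1}$.
\end{proposition}

\begin{proposition}\label{P-runge}
Let $r<1$ and $m\ge0$, and let $u\in C^\infty(\R^3)$ be harmonic in $\cO_r$. Then $u$ is a limit in $C^m(\overline{\cO_r})$ of harmonic polynomials, and also of functions $\mathcal A[\bar g]$ with $\bar g\in C_0^\infty(\Sigma)$.
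\end{proposition}

Propositions \ref{P-imp} and \ref{P-whole} are proved in Sections \ref{S-quad} and \ref{S-whole}, and the other two in Section \ref{S-design}.

\subsection{The ideal trajectory}

Let the data of Theorem \ref{short} be given, and set $m=k+2$. Choose a compact neighbourhood $K'\subset U_r$ of $K$. Let
\[
R(x,v)=(x,-v),\qquad\Lambda=K'\cup\bigcup_aR\Phi_a(K').
\]
Choose $r_0<r$ with $\Lambda\subset U_{r_0}$, an open Euclidean ball $B\subset\cO_{r_0}$ centred at $0$, and $r_1$ with $\overline{\cO_{r_1}}\subset B$. Let $W_j$ and $\xi_{j,\theta}$ be given by Proposition \ref{P-gather}.

The maps $\xi_{j,\theta}\circ\pi$ and $\xi_{j,\theta}\circ\pi\circ\Phi_a$ form a compact family of submersions from $K'$ to $\overline{\cO_{r_0}}$. So there are a constant $A$ and an open neighbourhood $\mathcal N$ of this family in $C^m(K')$ such that
\begin{equation}\label{N}
X(K')\subset\cO_r\quad\text{and}\quad[X]\le A\qquad\text{for all }X\in\mathcal N.
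\end{equation}
We now choose, in this order, a small number $\eta>0$, a sequence $S$, a sequence $P$, and a small number $\lambda>0$.

\medskip\noindent{\bf 1. Gathering.} Let
\[
S=\sD_{\tau_N}\sK_{W_N/\tau_N}\cdots\sD_{\tau_1}\sK_{W_1/\tau_1}.
\]
If $(X,V)$ is the state before the $j$-th kick, the position at time $\theta\tau_j$ after this kick is
\[
X-\theta\nabla W_j(X)+\theta\tau_jV .
\]
The map $V$ may be very large, but it depends only on $\tau_1,\dots,\tau_{j-1}$. We can therefore choose $\tau_1,\dots,\tau_N$ successively so small that $S$ lasts less than $\eta$ and its positions are $\eta$-close to the maps $\xi_{j,\theta}\circ\pi$ in $C^m(\Lambda)$. For small $\eta$ it follows that $\pi S(\Lambda)\subset B$. It also follows that the positions of $S$, and their compositions with $R\Phi_a$, belong to $\mathcal N$.

Let $S^*$ be the sequence with the same factors in the reverse order. Every kick or drift $\mathsf E$ satisfies $\mathsf ER\mathsf E=R$. Hence $S^*=RS^{-1}R$, and when $S^*$ starts from $RS(z)$ it runs backwards through the positions of $S$ started from $z$. We set
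\[
\tilde\Phi_a=(S^*)^{-1}\Phi_aS^{-1}\in\Ham .
\]
Both $S(K')$ and $\tilde\Phi_aS(K')=RSR\Phi_a(K')$ are compact subsets of $B\times\R^3$.

\medskip\noindent{\bf 2. Focusing.} As in \cite{BP}, we use a dilation to accelerate the free motion. Define the lens $\sL_\lambda=\sK_{|x|^2/(2\lambda)}$ and the dilation $\sM_\lambda(x,v)=(\lambda x,v/\lambda)$. A direct computation gives
\[
\sD_\lambda\sL_\lambda=\sM_\lambda J_\lambda,\qquad\sL_\lambda\sD_\lambda\sM_\lambda=J'_\lambda,
\]
where $J_\lambda(x,v)=(v,-x+\lambda v)$ and $J'_\lambda(x,v)=(v+\lambda x,-x)$. Both maps tend to $J(x,v)=(v,-x)$ as $\lambda\to0$. Moreover
\[
\sM_\lambda\sD_\tau\sM_\lambda^{-1}=\sD_{\lambda^2\tau},\qquad\sM_\lambda\sK_F\sM_\lambda^{-1}=\sK_{F(\cdot/\lambda)}.
\]
Thus if $P$ is a harmonic sequence of duration $T_P$, then $P^\lambda=\sM_\lambda P\sM_\lambda^{-1}$ is a harmonic sequence of duration $\lambda^2T_P$. Our ideal trajectory is the sequence
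\begin{equation}\label{Q}
Q=S^*\circ(\sL_\lambda\sD_\lambda)\circ P^\lambda\circ(\sD_\lambda\sL_\lambda)\circ S=S^*J'_\lambda\,P\,J_\lambda S .
\end{equation}
By Proposition \ref{P-imp}, all its kicks are given by impulses.

By Proposition \ref{P-whole}, we can take $P_a$ as close as we wish to $J^{-1}\tilde\Phi_aJ^{-1}$. If we then take $\lambda$ small, the map $J'_\lambda P_aJ_\lambda S$ is as close as we wish to $\tilde\Phi_aS=RSR\Phi_a$ in $C^m(K')$. In particular we can ensure that
\begin{equation}\label{Qclose}
\|Q_a-\Phi_a\|_{C^m(K')}<\eta\quad\text{for all }a,\qquad Q\text{ lasts less than }3\eta .
\end{equation}

\subsection{Estimate of the self-consistent field}

We estimate the integral \eqref{I} for the positions of $Q$, regarded as functions of the initial point $\zeta\in K'$. We go through the five phases of \eqref{Q}. In each of them $t$ is counted from the beginning of the phase. Implicit constants may depend on $S$ and $P$, but not on $\lambda$.

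\emph{First and fifth phases.} We take $s=1$. In the first phase the positions belong to $\mathcal N$. The fifth phase starts as close as we wish to $RSR\Phi_a(\zeta)$, and $S^*$ retraces the positions of $S$. So its positions belong to $\mathcal N$ as well. By \eqref{N}, these two phases contribute at most $2\Theta(A)\eta$.

\emph{Second phase.} With $(x,v)=S(\zeta)$ and $0\le t\le\lambda$, the position is $X=(1-t/\lambda)x+tv$. It lies in $B$ when $\lambda$ is small. We take
\[
s=\big((1-t/\lambda)^2+t^2\big)^{1/2}.
\]
Then $X/s=x\cos\vartheta+v\sin\vartheta$ for some angle $\vartheta(t)$. These maps of $\zeta$ form a compact family of submersions, so $[X/s]=O(1)$. The contribution is therefore bounded by a constant times
\[
\int_0^\lambda\frac{dt}{s(t)}=\lambda\int_0^1\frac{du}{\sqrt{(1-u)^2+\lambda^2u^2}}=O(\lambda|\log\lambda|).
\]

\emph{Third phase.} The position is $X=\lambda X^P_{a,t/\lambda^2}\circ J_\lambda S$, where $X^P$ denotes the positions of $P$. It lies in $B$ when $\lambda$ is small. With $s=\lambda$ we have $[X/s]=O(1)$. The phase lasts $\lambda^2T_P$, so it contributes $O(\lambda)$.

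\emph{Fourth phase.} With $(x,v)=P_aJ_\lambda S(\zeta)$ and $0\le t\le\lambda$, the position is $X=\lambda x+(t/\lambda)v$. Here $v$ is close to $\pi\tilde\Phi_aS(\zeta)$, which stays in a compact subset of $B$. So again $X\in B$. We take $s=(\lambda^2+t^2/\lambda^2)^{1/2}$. As in the second phase, the contribution is $O(\lambda|\log\lambda|)$.

\medskip
Reducing $\lambda$ if necessary, we conclude that the positions of $Q$ map $K'$ into a compact subset of $\cO_r$, and that
\begin{equation}\label{Ismall}
I<(2\Theta(A)+1)\eta .
\end{equation}

\subsection{Back to smooth controls on $\Sigma$}

The sequence $Q$ is now fixed. We modify it in three steps, each of which is an arbitrarily small perturbation of the result of the previous one.

First, by Lemma \ref{subst}, we replace $Q$ by a harmonic sequence.

Second, by Proposition \ref{P-runge}, we replace each of its finitely many harmonic polynomials by a function $\mathcal A[\bar g]$ which is close to it in $C^{m+2}(\overline{\cO_r})$.

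Third, we replace each kick $\sK_{c\mathcal A[\bar g]}$ by a time interval of length $\sigma$ on which
\[
g(t,x)=\sigma^{-1}\beta(t/\sigma)\,\bar g(x),\qquad\beta\in C_0^\infty(0,1),\quad\int\beta=1 .
\]
In the time variable $t/\sigma$, the test flow solves $X'=\sigma V$, $V'=-c_a\beta\,\nabla\mathcal A[\bar g](X)$. As $\sigma\to0$, it converges to the kick and its positions converge to $\pi$. During the drifts we take $g=0$.

On all the inserted intervals we set $s=1$. There the positions are close in $C^m(K')$ to one of finitely many fixed submersions, and the total inserted time is arbitrarily small. On the original intervals $s$ is bounded from below, and the positions are uniformly close to those of $Q$. Hence the strict inequalities \eqref{Qclose} and \eqref{Ismall} persist, and the positions remain in $\cO_r$.

We have thus built $g\in C_0^\infty((0,\tau)\times\Sigma)$, with $\tau<3\eta$, whose test flows satisfy \eqref{Ismall} and $\|\Psi_{a,\tau}-\Phi_a\|_{C^m(K')}<\eta$. Since $A$ does not depend on $\eta$, Proposition \ref{pert} applies when $\eta$ is small. It gives a confined solution whose characteristics from $K$ stay in $U_r$, and
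\[
\|Z_{a,\tau}-\Phi_a\|_{C^k(K)}\le\|(\Psi_{a,\tau}-\Phi_a)\circ Y_{a,\tau}\|_{C^k(K)}+\|\Phi_a\circ Y_{a,\tau}-\Phi_a\|_{C^k(K)}\le C\eta,
\]
with $C$ independent of $\eta$. This proves Theorem \ref{short}. \qed

\section{The quadratic effect of harmonic pulses. Proof of Proposition \ref{P-imp}}\label{S-quad}

By Lemma \ref{subst} and a diagonal argument, in Definition \ref{defimp} we may use any sequences whose kicks are given by impulses. In particular a sum of impulses is an impulse. Let $\mathcal E$ be the set of tuples all of whose real multiples are impulses. It is a vector space, and it contains $c\alpha$ for every harmonic polynomial $\alpha$.

The next lemma is the counterpart of the mechanism of \cite{GKS}. Formula \eqref{pond} is also the classical analogue of a limit used in \cite{DN}, see \cite{KPS}.

\begin{lemma}\label{square}
If $F\in\mathcal E$, then $\mu|\nabla F|^2$ is an impulse for every $\mu\ge0$.
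\end{lemma}

\begin{proof}
The map $\sK_{-F/\sigma}\sD_{\pm\sigma^2}\sK_{F/\sigma}$ sends $(x,v)$ to $(x',v')$, where
\[
x'=x\mp\sigma\nabla F_a(x)\pm\sigma^2v,\qquad v'=v+\frac{\nabla F_a(x')-\nabla F_a(x)}{\sigma}.
\]
By Taylor's formula, as $\sigma\to0$,
\begin{equation}\label{pond}
\sK_{-F/\sigma}\sD_{\pm\sigma^2}\sK_{F/\sigma}\longrightarrow\sK_{\pm|\nabla F|^2/2}.
\end{equation}
With the sign $+$, the left-hand side is a sequence of duration $\sigma^2$ whose positions are $\pi+O(\sigma)$. It remains to replace $F$ by $\sqrt{2\mu}\,F$.
\end{proof}

To separate the species, we use the fact that a uniform field displaces them by different amounts.

\begin{lemma}\label{deriv}
If $F\in\mathcal E$, then $c\,\partial_1F\in\mathcal E$.
\end{lemma}

\begin{proof}
The harmonic sequences $\mathsf T_\pm=\sK_{\pm cx_1/\sigma^2}\sD_{\sigma^3}\sK_{\mp cx_1/\sigma^2}$ act by
\[
\mathsf T_\pm(x,v)=(x\pm\sigma c_ae_1+\sigma^3v,\,v).
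\]
Hence $\sK_{-F/\sigma}\mathsf T_-\sK_{F/\sigma}\mathsf T_+$ sends $(x,v)$ to $(x'',v'')$, where
\[
x'=x+\sigma c_ae_1+\sigma^3v,\qquad x''=x+2\sigma^3v-\sigma^2\nabla F_a(x'),\qquad v''=v-\frac{\nabla F_a(x')-\nabla F_a(x'')}{\sigma}.
\]
This sequence lasts $2\sigma^3$, its positions are $\pi+O(\sigma)$, and it converges to $\sK_{c\,\partial_1F}$. The same applies to every real multiple of $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-imp}]
The operator $\partial_1$ maps the harmonic polynomials onto themselves. Indeed, if $\alpha$ is such a polynomial and $\tilde\alpha=\int_0^{x_1}\alpha$, then $\partial_1\Delta\tilde\alpha=0$. So $\Delta\tilde\alpha$ is the Laplacian of a polynomial in $(x_2,x_3)$, which we subtract from $\tilde\alpha$.

By Lemma \ref{deriv} and induction, $\mathcal E$ therefore contains $c^j\alpha$ for every $j\ge1$ and every harmonic polynomial $\alpha$. The $c_a$ are nonzero and distinct, so the vectors $c,c^2,\dots,c^n$ span $\R^n$. (This Vandermonde argument is familiar in ensemble control \cite{LK}.) Hence $\mathcal E$ contains all tuples of harmonic polynomials. Finally
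\[
|\nabla(x_1x_2)|^2+|\nabla(x_2x_3)|^2+|\nabla(x_1x_3)|^2=2|x|^2,
\]
so $\mu|x|^2$ is an impulse for $\mu\ge0$, by Lemma \ref{square}.
\end{proof}

\begin{remark}\label{sub}
The sign condition cannot be removed: every impulse satisfies $\Delta F_a\ge0$. To see this, follow the particles starting with $v=0$ along a harmonic sequence whose positions are $C^1$-close to $\pi$. The matrix $G=D_xV\,(D_xX)^{-1}$ is symmetric and vanishes initially. Harmonic kicks preserve its trace, and $\dot G=-G^2$ during the drifts. Hence $\operatorname{tr}G\le0$, while the final value of $G$ converges to $-\nabla^2F_a$.
\end{remark}

\section{Test particles in the whole space. Proof of Proposition \ref{P-whole}}\label{S-whole}

Let $\mathcal S$ be the closure of the set of harmonic sequences, regarded as tuples of maps. It is a closed semigroup. It contains the forward drifts and the kicks given by impulses, in particular the lenses.

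\medskip\noindent{\bf 1. Reversing the drift.} We use the classical observation that a periodic motion can be reversed by completing its period. On each pair $(x_j,v_j)$, the map $\sD_\tau\sL_\tau$ has the matrix
\[
\begin{pmatrix}0&\tau\\-1/\tau&1\end{pmatrix},
\]
whose determinant and trace are equal to $1$. Hence $(\sD_\tau\sL_\tau)^6=\Id$, and
\[
\sD_{-\tau}=\sL_\tau(\sD_\tau\sL_\tau)^5\in\mathcal S\qquad\text{for all }\tau>0.
\]
Also $J=\sL_1\sD_1\sL_1$ and $J^{-1}=J^3$ belong to $\mathcal S$.

\medskip\noindent{\bf 2. All polynomial kicks.} Fix a species $a$. Let $\mathcal F$ be the set of polynomials $F$ such that, for all $t\in\R$, the tuple acting as $\sK_{tF}$ on this species and as the identity on the others lies in $\mathcal S$. This is a vector space, which contains the harmonic polynomials by Proposition \ref{P-imp}.

Both signs are now available in \eqref{pond}. Thus $F\in\mathcal F$ implies $|\nabla F|^2\in\mathcal F$, and by polarization
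\begin{equation}\label{polar}
F,G\in\mathcal F\quad\Longrightarrow\quad\nabla F\cdot\nabla G\in\mathcal F .
\end{equation}
For $i\ne j$, the space $\mathcal F$ contains $x_i^2-x_j^2$ and $|\nabla(x_ix_j)|^2=x_i^2+x_j^2$, hence $x_i^2$. By \eqref{polar} it is invariant under the operators $x_i\partial_i$. It is therefore spanned by the monomials that it contains.

In particular $\mathcal F$ contains $x_1^d$, which is a monomial of the harmonic polynomial $\operatorname{Re}(x_1+\mathrm ix_2)^d$. Taking $G=x_ix_j$ in \eqref{polar}, we see that $\mathcal F$ is invariant under $x_i\partial_j+x_j\partial_i$. So in any monomial of $\mathcal F$ we may replace a factor $x_j$ by $x_i$. It follows that $\mathcal F$ contains all polynomials.

\medskip\noindent{\bf 3. All Hamiltonian diffeomorphisms.} This step is the known density of compositions of shears, see \cite{Tu,BT}. We recall the argument.

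Conjugating by $J$, we find that $\mathcal S$ also contains the shears $(x,v)\mapsto(x+\nabla G(v),v)$, for every polynomial $G$, acting on the species $a$ alone. So $\mathcal S$ contains the group $\mathcal G$ generated by the two kinds of shears. The quadratic shears generate the linear symplectic group, which acts transitively on nonzero linear forms. Since $\mathcal G$ contains the flow of the Hamiltonian $x_1^d$, it contains the flow of $\ell^d$ for every linear form $\ell$ on $\R^6$ and every $d$. These powers span the space of polynomials on $\R^6$.

Now let $\Phi\in\Ham$ be generated by $H(t,z)$, and fix a compact set $K$ and an integer $m$. The trajectories issued from a neighbourhood of $K$ stay in some ball. On a larger ball, approximate $H$ in $L^\infty_tC^{m+2}_z$ by a Hamiltonian which is piecewise constant in $t$ and polynomial in $z$. Its time-one map approximates $\Phi$ in $C^m(K)$.

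On each time step, write the polynomial as a linear combination of powers $\ell^d$ and apply the Lie--Trotter product formula. This formula converges in $C^m$ on compact sets on which the limiting flow exists, as one sees by applying it to the vector fields prolonged to $m$-jets. Hence $\Phi$ is a limit of elements of $\mathcal G$.

So $\mathcal S$ contains the tuple acting as $\Phi$ on the species $a$ and as the identity on the others. Composing over $a$ proves Proposition \ref{P-whole}. \qed

\section{Design of the control according to the chamber. Proofs of Propositions \ref{P-gather} and \ref{P-runge}}\label{S-design}

\subsection{Localization of the voltage}

Proposition \ref{P-runge} is a form of Runge's theorem, and we give the usual duality proof. The sets $\R^3\setminus\overline{\cO_r}$ and $\Omega\setminus\overline{\cO_r}$ are connected, because a path meeting $\overline{\cO_r}$ can be rerouted in the connected shell $\cO\setminus\overline{\cO_r}$.

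A continuous linear form on $C^m(\overline{\cO_r})$ defines a distribution $\nu$ supported in $\overline{\cO_r}$. By the Hahn--Banach theorem, it suffices to prove that $\langle\nu,u\rangle=0$ whenever $\nu$ annihilates one of the two families.

Suppose that $\nu$ annihilates the harmonic polynomials, and let $w=\Gamma*\nu$. For large $|x|$, the function $\Gamma(x-\cdot)$ expands in harmonic polynomials near $\overline{\cO_r}$, so $w(x)=0$. By analyticity, $w=0$ outside $\overline{\cO_r}$.

Suppose instead that $\nu$ annihilates all the functions $\mathcal A[\bar g]$. Let $w$ solve $-\Delta w=\nu$ in $\Omega$ with $w=0$ on $\partial\Omega$. It is smooth up to the wall outside $\overline{\cO_r}$, and Green's formula gives $\langle\nu,\mathcal A[\bar g]\rangle=-\int_\Sigma\bar g\,\partial_nw$. So the Cauchy data of $w$ vanish on $\Sigma$. By unique continuation, $w=0$ in $\Omega\setminus\overline{\cO_r}$.

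In both cases $\nu=-\Delta w$ with $w$ supported in $\overline{\cO_r}$, and hence $\langle\nu,u\rangle=-\langle w,\Delta u\rangle$. All the derivatives of $\Delta u$ vanish on $\overline{\cO_r}$. A compactly supported distribution annihilates every function which vanishes to infinite order on its support \cite[Theorem 2.3.3]{Ho}. Thus $\langle\nu,u\rangle=0$. \qed

\subsection{Gathering the plasma}

To prove Proposition \ref{P-gather} we move a boundary by solving Neumann problems, as in the Lagrangian controllability results of Glass and Horsin \cite{GHo}. Here the quadratic term in \eqref{W} allows the volume to decrease.

Let $\varrho=|\chi^{-1}|$. This function is locally Lipschitz in $\cO$ and smooth away from $0$. For $r\in[r_1,r_0]$, solve
\[
\Delta\tilde W=6\mu\ \text{ in }\cO_r,\qquad\partial_n\tilde W=1\ \text{ on }\partial\cO_r,\qquad\text{where }6\mu=\frac{|\partial\cO_r|}{|\cO_r|}>0 .
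\]
The function $\tilde W-\mu|x|^2$ is harmonic in $\cO_r$ and extends smoothly to $\R^3$. By Proposition \ref{P-runge}, we can approximate it in $C^1(\overline{\cO_r})$ by a harmonic polynomial. This gives $W$ of the form \eqref{W} with $\nabla W\cdot\nabla\varrho>0$ on $\{\varrho=r\}$.

By compactness, there are a finite family of such functions and constants $\kappa>0$ and $0<\delta<\min(r_1,1-r_0)$ with the following property. For each $r\in[r_1,r_0]$, some $W$ of the family satisfies
\[
\nabla W\cdot\nabla\varrho\ge2\kappa\quad\text{on }\{|\varrho-r|\le\delta\}.
\]
Let $h>0$ be small, independently of $r$, and let $x\in\overline{\cO_r}$ and $\theta\in[0,1]$. If $\varrho(x)\ge r-\delta$, Taylor's formula gives
\[
\varrho(x-\theta h\nabla W(x))\le\varrho(x)-\kappa\theta h .
\]
Otherwise $\varrho(x-\theta h\nabla W(x))\le r-\delta+Ch\le r-\kappa h$. Hence $\Id-\theta h\nabla W$ maps $\overline{\cO_r}$ into $\overline{\cO_{r-\kappa\theta h}}$, and its differential is invertible there because $h$ is small.

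We apply this for $r=r_0,\ r_0-\kappa h,\ r_0-2\kappa h,\dots$, until the radius is smaller than $r_1$. The successive functions $hW$ are the required $W_1,\dots,W_N$. \qed

\end{document}
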